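# Accelerated Semidefinite Programming with Adaptive Subspace Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-order methods for semidefinite programs come in two kinds. Some reach accuracy $\varepsilon$ in $\tilde O(1/\varepsilon)$ iterations, but diagonalize a matrix at each of them. Others rely on matrix–vector products, but take $\tilde O(\varepsilon^{-2})$ iterations and $\tilde O(\varepsilon^{-5/2})$ products. We give a randomized method with the iteration count of the first kind and the average iteration cost of the second. It combines: i) random subspaces adapted to the recent changes of the iterate; ii) anchors that keep these changes small at all time scales. The method uses $\tilde O(\varepsilon^{-3/2})$ products and $\tilde O(1/\varepsilon)$ rank-one evaluations of the constraints. We prove that the latter number is optimal up to logarithms.

## 1. Introduction

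Our subject is the semidefinite program in saddle-point form

$$
\mathrm{OPT}=\min_{y\in\Delta_m}\lambda_{\max}(\mathcal Ay)=\max_{X\in\mathcal S}\ \min_{i\le m}\ \langle A_i,X\rangle,\qquad \mathcal Ay=\sum_{i=1}^m y_iA_i. \tag{1}
$$

Here $m\ge2$, the $A_i$ are symmetric $n\times n$ matrices of operator norm at most 1, $\Delta_m$ is the simplex, and $\mathcal S=\{X\succeq0:\operatorname{tr}X=1\}$. Feasibility of trace-bounded semidefinite programs takes this form, and so do many relaxations of combinatorial problems; see e.g. [3, 6]. We measure accuracy by

$$
\operatorname{gap}(y,X)=\lambda_{\max}(\mathcal Ay)-\min_i\langle A_i,X\rangle .
$$

We write $\mathrm{nnz}$ for $m+n$ plus the total number of nonzero entries of the $A_i$. The notation $\tilde O$ hides powers of $\ln(mn/\varepsilon)$.

Entropic methods solve (1) in $\tilde O(1/\varepsilon)$ iterations [20, 21]. Each iteration forms a dense matrix exponential, which is out of reach for large $n$. Much work has therefore gone into replacing the exponential by its action on a few random vectors; see [2, 3, 4, 6, 12, 24]. The resulting noise destroys the fast rate: with $k$ vectors per iteration, the gap after $T$ iterations is $\tilde O(1/T+1/\sqrt{kT})$ [4]. These methods thus process about $\varepsilon^{-2}$ vectors, each at the price of $\varepsilon^{-1/2}$ products. The best bound we know for (1) that is nearly linear in the input size is $\tilde O(\mathrm{nnz}\cdot\varepsilon^{-5/2})$; see [6] for this bound and its history.

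This leaves a basic question: can the rate $1/T$ be kept with only polylogarithmically many vectors per iteration? Methods that track a dominant eigenspace [13, 16] are efficient when the solution has low rank, but they do not answer it in the worst case.

We show that the answer is yes, with the number of vectors counted on average and no assumption on the solution.

| Method | Iterations | Running time |
|---|---|---|
| Exact exponentials [20, 21] | $\tilde O(\varepsilon^{-1})$ | $\tilde O((\mathrm{nnz}+n^3)\,\varepsilon^{-1})$ |
| Sketched exponentials, see [6] | $\tilde O(\varepsilon^{-2})$ | $\tilde O(\mathrm{nnz}\cdot\varepsilon^{-5/2})$ |
| Theorems 1 and 2 | $\tilde O(\varepsilon^{-1})$ | $\tilde O(\mathrm{nnz}\cdot\varepsilon^{-3/2})$ |

The last entry uses fast matrix multiplication; with classical multiplication, a term $\tilde O(n\varepsilon^{-2})$ is added. We also prove that the number of rank-one evaluations of the constraints made by our method is optimal up to logarithms. We do not determine the optimal number of matrix–vector products: our results place it between $\varepsilon^{-1}$ and $\varepsilon^{-3/2}$.

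The general idea of keeping a stale estimate and adapting the sampling sparingly comes from the adaptive subspace descent of Grishchenko, Iutzeler and Malick [14]. Their method refreshes a stored variable only on a random subspace. This subspace contains all the directions identified as active, plus a few random ones, and its distribution is changed only after a waiting time matched to the cost of the change. Our sketches of the matrix exponential resemble this selection. The active directions are those along which the exponential has recently moved, and about $k$ of them are identified once every $k$ iterations, for every dyadic $k$.

Section 2 introduces the oracles and the subspace selection. Section 3 presents the algorithm, proves its rate, and relates it to earlier work. Section 4 contains the lower bound. All computations are in exact arithmetic.

## 2. Randomized subspace estimation

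This section prepares two tools. Section 2.1 removes the trace constraint, so that exponentials never have to be normalized. Section 2.2 shows how to evaluate the constraints at a matrix from a low-dimensional random subspace. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ denote the operator, Frobenius and trace norms.

### 2.1. Oracles and lifting

**Definition 1 (Products and probes).** A *product* maps $(\xi,v)\in\mathbb R^m\times\mathbb R^n$ to $(\mathcal A\xi)v$. A *probe* maps $(v,v')\in\mathbb R^n\times\mathbb R^n$ to $(v^\top A_iv')_{i\le m}$.

Both cost $O(\mathrm{nnz})$ operations. Let $N=2m$, and for $a=(i,s)\in\{1,\dots,m\}\times\{\pm1\}$ set

$$
H_a=\tfrac12(A_i+sI),\qquad b_a=\tfrac s2 .
$$

Then $\|H_a\|\le1$. We write $\mathcal Hu=\sum_au_aH_a$ and $\mathcal H^*X=(\operatorname{tr}H_aX)_a$. For $u\in\Delta_N$ and $X\succeq0$, define

$$
\mathcal L(u,X)=\langle\mathcal Hu,X\rangle-\langle b,u\rangle,\qquad (\pi u)_i=u_{(i,1)}+u_{(i,-1)} .
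$$

**Lemma 1 (Lifting).** *Let $X^\star\in\mathcal S$ be optimal in (1). For all $u\in\Delta_N$ and $X\succ0$,*

$$
\operatorname{gap}\Big(\pi u,\frac X{\operatorname{tr}X}\Big)\le2\Big(\max_{U\in\mathcal S}\mathcal L(u,U)-\min_{u'\in\Delta_N}\mathcal L(u',X)\Big),
\qquad
\mathcal L(u,X^\star)\ge\min_{u'\in\Delta_N}\mathcal L(u',X).
$$

*Proof.* For $U\in\mathcal S$ we have $2\mathcal L(u,U)=\langle\mathcal A\pi u,U\rangle$. Its maximum over $\mathcal S$ is $\lambda_{\max}(\mathcal A\pi u)$, and its value at $X^\star$ is at least OPT. Since $\|X-X/\operatorname{tr}X\|_1=|\operatorname{tr}X-1|$,

$$
2\min_{u'}\mathcal L(u',X)=\min_i\langle A_i,X\rangle-|\operatorname{tr}X-1|\le\min_i\Big\langle A_i,\frac X{\operatorname{tr}X}\Big\rangle\le\mathrm{OPT}.
$$

Both claims follow. ∎

### 2.2. Subspace selection

**Definition 2 (Adapted sketch).** Let $B$ be symmetric and $k\ge2$. Draw independent standard Gaussian matrices $\Omega\in\mathbb R^{n\times(2k+1)}$ and $G\in\mathbb R^{n\times k}$. Let $P$ be the orthogonal projector onto a $(2k+1)$-dimensional subspace containing the range of $B\Omega$, obtained by QR factorization. If $n<2k+1$, take $P=I$. Set

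$$
\operatorname{Sketch}(B,k)=\mathcal H^*\Big(BP+\tfrac1kB(I-P)GG^\top\Big).
$$

The identified subspace is kept in full, while its complement is sampled and reweighted. This is a Gaussian analogue of the second adaptive selection rule of [14]. For a single trace, it is essentially the Hutch++ estimator [19]. The matrix in parentheses is a sum of at most $3k+1$ rank-one terms. A sketch therefore costs $O(k)$ multiplications by $B$ and $O(k)$ probes.

**Lemma 2 (Error of a sketch).** *The error $e=\operatorname{Sketch}(B,k)-\mathcal H^*B$ satisfies*

$$
\mathbb E e=0,\qquad \mathbb E\|e\|_\infty^2\le44\,(\ln N)^2\,\frac{\|B\|_1^2}{k^2}.
$$

*Proof.* If $P=I$ the error is zero. Otherwise, let $R=B(I-P)$ and let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of $B$. With target rank $k\ge2$ and oversampling $k+1$, the second-moment bound in the proof of [15, Th. 10.5] gives

$$
\mathbb E\|R\|_F^2\le2\sum_{i>k}\sigma_i^2\le2\sigma_{k+1}\|B\|_1\le\frac{2\|B\|_1^2}k .
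$$

Condition on $\Omega$, and let $\gamma_1,\dots,\gamma_k$ be the columns of $G$. Then

$$
e_a=\frac1k\sum_{l=1}^k\gamma_l^\top H_aR\gamma_l-\operatorname{tr}(H_aR)
$$

is centered, with variance at most $2\|H_aR\|_F^2/k\le2\|R\|_F^2/k$.

A Gaussian polynomial $Y$ of degree two satisfies $\|Y\|_{L^q}\le(q-1)\|Y\|_{L^2}$ for $q\ge2$ [17, Th. 5.10]. Taking $q=2\ln N$, we obtain

$$
\mathbb E\big[\|e\|_\infty^2\mid\Omega\big]\le N^{2/q}(q-1)^2\,\frac{2\|R\|_F^2}k\le22\,(\ln N)^2\,\frac{\|R\|_F^2}k .
$$

Averaging over $\Omega$ concludes the proof. ∎

The error is of order $\|B\|_1/k$. A sketch of size $k$ can thus be reused $k$ times, for an accumulated error of order $\|B\|_1$. The algorithm is built on this observation.

## 3. Adaptive subspace primal–dual method

We now sketch differences of successive matrices, at all time scales at once. We describe the method in Section 3.1, analyze it in Section 3.2, count its operations in Section 3.3, and discuss it in Section 3.4.

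### 3.1. An algorithm with time-varying selection

Fix a horizon $T=2^J\ge8$, and set

$$
\ell=\ln(nNT),\qquad\rho=64\ell^2,\qquad\eta=\frac1{100\ell\rho},\qquad\alpha=\sum_{j=0}^J2^{-j}.
$$

Let $p$ be a polynomial such that

$$
|p(x)-\exp(x)|\le\frac1{nT}\qquad\text{for }x\in[-T-\ln n,\ \ln\rho]. \tag{2}
$$

The algorithm stores vectors $u_t\in\Delta_N$ and $\xi_t\in\mathbb R^N$. The latter represents the matrix

$$
X_t=\exp\Theta(\xi_t),\qquad\text{where }\ \Theta(\xi)=\mathcal H\xi-(\ln n)I .
$$

This matrix is never formed.

For $j=0,\dots,J$, cut $\{1,\dots,T\}$ into consecutive *blocks of level $j$*, each of length $2^j$. By convention, the first block of each level is preceded by the block $\{0\}$.

**Definition 3 (Anchors).** Let $\beta'$ be the level-$j$ block preceding the one that contains $t$. The level-$j$ anchors at time $t$ are

$$
\zeta_t^j=\frac1{|\beta'|}\sum_{s\in\beta'}\xi_s,\qquad W_t^j=\exp\Theta(\zeta_t^j),\qquad w_t^j\propto\exp\Big(\frac1{|\beta'|}\sum_{s\in\beta'}\ln u_s\Big),
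$$

where $w_t^j$ is normalized to lie in $\Delta_N$. We also set $\widetilde W_t^j=p(\Theta(\zeta_t^j))$ and $W_t^{J+1}=\widetilde W_t^{J+1}=0$.

In particular, $W_t^0=X_{t-1}$ and $w_t^0=u_{t-1}$. Hence

$$
X_{t-1}=\sum_{j=0}^J\big(W_t^j-W_t^{j+1}\big),
$$

and the $j$-th term of this sum is constant on each block of level $j$. We sketch it once per block.

**Algorithm 1.** Start from the uniform vector $u_0$ and $\xi_0=0$. For $t=1,\dots,T$:

1. For each level $j$, if $t$ opens a block of level $j$, draw with fresh randomness
$$g_t^j=\operatorname{Sketch}\big(\widetilde W_t^j-\widetilde W_t^{j+1},\,2^{j+1}\big).$$
Otherwise, keep $g_t^j=g_{t-1}^j$. Put $g_t=\sum_jg_t^j$.
2. Define $u_t\in\Delta_N$ by
$$u_t\propto\exp\Big(\frac1\alpha\Big[\sum_j2^{-j}\ln w_t^j-\eta(g_t-b)\Big]\Big).$$
3. Set
$$\xi_t=\frac1\alpha\Big[\sum_j2^{-j}\zeta_t^j+\eta(2u_t-u_{t-1})\Big].$$

Return $\bar y=\pi\big(\frac1T\sum_{t=1}^Tu_t\big)$ and $\bar X=\sum_{t=1}^TX_t\big/\sum_{t=1}^T\operatorname{tr}X_t$. The matrix $\bar X$ is represented by $\xi_1,\dots,\xi_T$.

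### 3.2. Analysis and convergence rate

**Theorem 1 (Convergence rate).** *With probability at least $9/10$, Algorithm 1 satisfies*

$$
\operatorname{gap}(\bar y,\bar X)\le\frac{4\cdot10^5\,\ell^5}T .
$$

The proof rests on two lemmas. The first shows that the anchors penalize motion at every scale. The second bounds the effect of the sketching errors by this same motion.

We use the relative entropy $D(U,X)=\operatorname{tr}(U\ln U-U\ln X-U+X)$, and its diagonal version for vectors. Since traces are not normalized, we stop the analysis at

$$
\tau=\min\big(\{t:\operatorname{tr}X_t>\rho\}\cup\{T\}\big).
$$

For all $t\le\tau$ and all $j$, we have

$$
\operatorname{tr}W_t^j\le\rho,\qquad\operatorname{tr}X_t\le2\rho,\qquad\|\widetilde W_t^j-W_t^j\|_1\le\frac1T. \tag{3}
$$

The first bound follows from the convexity of $\operatorname{tr}\exp$. For the second, $\ln X_t$ is a convex combination of the $\ln W_t^j$, plus a matrix of norm at most $3\eta\le\ln2$. For the third, induction gives $\|\xi_s\|_1\le3\eta s\le T$. The spectrum of $\Theta(\zeta_t^j)$ therefore lies in the interval of (2).

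We measure motion by

$$
M=\sum_{t\le\tau}\sum_{j=0}^J2^{-j}\|X_t-W_t^j\|_1^2,\qquad M'=\sum_{t\le\tau}\sum_{j=0}^J2^{-j}\|u_t-w_t^j\|_1^2,
$$

and the estimation error by

$$
\mathcal E(u)=\eta\sum_{t\le\tau}\langle\mathcal H^*X_{t-1}-g_t,\ u_t-u\rangle .
$$

**Lemma 3 (Decrease at all scales).** *For all $u\in\Delta_N$ and $U\in\mathcal S$,*

$$
\eta\sum_{t\le\tau}\big(\mathcal L(u_t,U)-\mathcal L(u,X_t)\big)+D(U,X_\tau)\le(J+1)\ln(nN)+7\eta\rho-\Big(\frac1{8\rho}-\eta^2\Big)M-\frac{M'}4+\mathcal E(u).
$$

*Proof.* Apply the identity $D(U,W)-D(U,X)-D(X,W)=\langle\ln X-\ln W,U-X\rangle$ to steps 3 and 2. This gives

$$
\begin{aligned}
\eta\langle\mathcal H(2u_t-u_{t-1}),U-X_t\rangle&=\sum_j2^{-j}\big[D(U,W_t^j)-D(U,X_t)-D(X_t,W_t^j)\big],\\
\eta\langle g_t-b,u_t-u\rangle&=\sum_j2^{-j}\big[D(u,w_t^j)-D(u,u_t)-D(u_t,w_t^j)\big].
\end{aligned} \tag{4}
$$

Fix a level $j$. The map $\Theta\mapsto D(U,\exp\Theta)$ is convex. The mean of $D(U,X_t)$ over a complete block is therefore at least $D(U,W)$, where $W$ is the anchor of the next block. So the complete blocks telescope, and a final incomplete block contributes at most the divergence to its own anchor. Hence

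$$
2^{-j}\sum_{t\le\tau}\big[D(U,W_t^j)-D(U,X_t)\big]\le D(U,X_0)\le\ln n .
$$

For $j=0$, the left side equals $D(U,X_0)-D(U,X_\tau)$. The same argument applies to the vectors, with the bound $\ln N$, because $D(u,\operatorname{softmax}\theta)$ is convex in $\theta$.

By (3) and Pinsker's inequality (Lemma 5 in the appendix),

$$
D(X_t,W_t^j)\ge\frac{\|X_t-W_t^j\|_1^2}{8\rho},\qquad D(u_t,w_t^j)\ge\frac{\|u_t-w_t^j\|_1^2}2 .
$$

The sum over $t\le\tau$ of both lines of (4) is thus at most

$$
(J+1)\ln(nN)-D(U,X_\tau)-\frac M{8\rho}-\frac{M'}2. \tag{5}
$$

Now let $\phi_t=\langle\mathcal H(u_t-u),X_t-U\rangle$. Expanding the products gives

$$
\begin{aligned}
\mathcal L(u_t,U)-\mathcal L(u,X_t)={}&\langle\mathcal H(2u_t-u_{t-1}),U-X_t\rangle+\langle\mathcal H^*X_{t-1}-b,u_t-u\rangle\\
&+\phi_t-\phi_{t-1}+\langle\mathcal H(u_t-u_{t-1}),X_t-X_{t-1}\rangle .
\end{aligned}
$$

Multiply by $\eta$ and sum over $t\le\tau$. The first two terms contribute at most (5) plus $\mathcal E(u)$. By (3), $\phi_\tau-\phi_0\le2(2\rho+1)+4\le7\rho$. The last term contributes at most

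$$
\sum_{t\le\tau}\Big(\tfrac14\|u_t-u_{t-1}\|_1^2+\eta^2\|X_t-X_{t-1}\|_1^2\Big)\le\frac{M'}4+\eta^2M .
$$

Adding these bounds proves the lemma. ∎

**Lemma 4 (Accumulated sketching error).** *There is a random variable $Q\ge0$ such that, simultaneously for all $u\in\Delta_N$,*

$$
\mathcal E(u)\le\frac{M'}4+2\eta+2(J+1)+\eta^2Q,
$$

*and $\mathbb EQ\le3036\,\ell^3\,\mathbb EM+4301\,\ell^4\rho^2$.*

*Proof.* Let $\mathcal B$ be the set of blocks, of all levels, whose first index is at most $\tau$. For a block $\beta$ of level $j$, the following quantities do not depend on $t\in\beta$:

$$
w_\beta=w_t^j,\qquad B_\beta=W_t^j-W_t^{j+1},\qquad\widetilde B_\beta=\widetilde W_t^j-\widetilde W_t^{j+1},\qquad e_\beta=g_t^j-\mathcal H^*\widetilde B_\beta .
$$

Define

$$
S=\sum_{\beta\in\mathcal B}|\beta|^2\|e_\beta\|_\infty^2,\qquad Z=\sum_{\beta\in\mathcal B}|\beta|\big(e_\beta-\langle e_\beta,w_\beta\rangle\mathbf 1\big),\qquad Q=2S+\|Z\|_\infty^2 .
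$$

*Pathwise bound.* We have $g_t=\mathcal H^*\widetilde W_t^0+\sum_{\beta\ni t}e_\beta$. By (3), the difference between $\widetilde W_t^0$ and $X_{t-1}$ contributes at most $2\eta$ to $\mathcal E(u)$. Thus

$$
\mathcal E(u)\le2\eta+\eta\sum_{\beta\in\mathcal B}\ \sum_{t\in\beta,\,t\le\tau}\big(\langle e_\beta,w_\beta-u_t\rangle+\langle e_\beta,u-w_\beta\rangle\big).
$$

For the first inner products, Young's inequality gives

$$
\eta\langle e_\beta,w_\beta-u_t\rangle\le\frac{\|u_t-w_\beta\|_1^2}{4|\beta|}+\eta^2|\beta|\,\|e_\beta\|_\infty^2 .
$$

These terms sum to at most $M'/4+\eta^2S$.

The second inner products would sum to $\langle Z,u\rangle\le\|Z\|_\infty$ if all blocks of $\mathcal B$ were complete. At most one block per level is incomplete, and it changes the sum by at most $2|\beta|\,\|e_\beta\|_\infty$. By Cauchy–Schwarz, the total change is at most $2\sqrt{(J+1)S}$. The first claim now follows from

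$$
\eta\|Z\|_\infty\le\tfrac14+\eta^2\|Z\|_\infty^2,\qquad2\eta\sqrt{(J+1)S}\le J+1+\eta^2S .
$$

*Expectation.* Order the blocks by the time at which their sketch is drawn. The event $\{\beta\in\mathcal B\}$, the anchor $w_\beta$ and the matrix $\widetilde B_\beta$ are all determined before that draw. By Lemma 2, $Z$ is a sum of martingale differences, of sup-norm at most $2|\beta|\,\|e_\beta\|_\infty$. Lemma 6 in the appendix gives $\mathbb E\|Z\|_\infty^2\le22\ell\,\mathbb ES$. Using Lemma 2 again, with $k=2|\beta|$, we get

$$
\mathbb EQ\le23\ell\,\mathbb ES\le253\,\ell^3\ \mathbb E\sum_{\beta\in\mathcal B}\|\widetilde B_\beta\|_1^2. \tag{6}
$$

If $\beta$ has level $j<J$ and is contained in $\{1,\dots,\tau\}$, then

$$
\|B_\beta\|_1^2\le\frac2{|\beta|}\sum_{t\in\beta}\big(\|X_t-W_t^j\|_1^2+\|X_t-W_t^{j+1}\|_1^2\big).
$$

Such blocks contribute at most $2M+4M=6M$ in total. At most $J+1\le2\ell$ other blocks lie in $\mathcal B$, and each has $\|B_\beta\|_1\le2\rho$.

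Finally, there are fewer than $2T$ blocks, and $\|\widetilde B_\beta-B_\beta\|_1\le2/T$ for $\beta\in\mathcal B$. Therefore

$$
\sum_{\beta\in\mathcal B}\|\widetilde B_\beta\|_1^2\le2(6M+8\ell\rho^2)+\frac{16}T\le12M+17\ell\rho^2 .
$$

Substituting in (6) finishes the proof. ∎

*Proof of Theorem 1.* Let $\hat u$ and $\hat X$ be the means of $u_t$ and $X_t$ over $1\le t\le\tau$. Since $T\ge8$, we have $(J+1)(\ln(nN)+2)\le2\ell^2$. Lemmas 3 and 4 give, for all $u\in\Delta_N$ and $U\in\mathcal S$,

$$
\eta\tau\big(\mathcal L(\hat u,U)-\mathcal L(u,\hat X)\big)+D(U,X_\tau)\le\Xi, \tag{7}
$$

where

$$
\Xi=2\ell^2+8\eta\rho+\eta^2Q-\Big(\frac1{8\rho}-\eta^2\Big)M .
$$

Our parameters satisfy $\eta^2(3036\,\ell^3+1)\le1/(8\rho)$ and $8\eta\rho+4301\,\eta^2\ell^4\rho^2\le\ell^2$. The variable $M$ is bounded by (3), so $\mathbb E\Xi\le3\ell^2$.

In (7), take $U=X^\star$ and let $u$ minimize $\mathcal L(\cdot,\hat X)$. Lemmas 1 and 5 yield

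$$
\Xi\ge D(X^\star,X_\tau)\ge\max\big\{0,\ \tfrac12\operatorname{tr}X_\tau-1\big\}.
$$

By Markov's inequality, $\Xi<30\ell^2$ with probability at least $9/10$. On this event, $\operatorname{tr}X_\tau<60\ell^2+2\le\rho$, which forces $\tau=T$. Maximizing the bracket in (7) over $(u,U)$ and applying Lemma 1, we obtain

$$
\operatorname{gap}(\bar y,\bar X)\le\frac{60\ell^2}{\eta T}=\frac{384000\,\ell^5}T. \qquad∎
$$

### 3.3. Cost of the method

**Theorem 2 (Complexity).** *For $\varepsilon\in(0,1)$ and a suitable horizon $T=\tilde O(1/\varepsilon)$, Algorithm 1 reaches $\operatorname{gap}(\bar y,\bar X)\le\varepsilon$ with probability at least $9/10$. It uses $\tilde O(1/\varepsilon)$ probes and $\tilde O(\varepsilon^{-3/2})$ products. Its running time is $\tilde O(\mathrm{nnz}\cdot\varepsilon^{-3/2})$ with fast matrix multiplication, and $\tilde O(\mathrm{nnz}\cdot\varepsilon^{-3/2}+n\varepsilon^{-2})$ without it.*

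*Proof.* Take the least admissible $T$ for which the bound of Theorem 1 is at most $\varepsilon$. Level $j$ draws $T/2^j$ sketches of size $2^{j+1}$. The whole run therefore makes $O(T\ln T)$ probes and $O(T\ln T)$ multiplications by matrices $p(\Theta(\zeta))$.

By [22, Th. 4.1], $\exp(-x)$ can be approximated within $\delta$ on $[0,L]$ by a polynomial of degree $O\big(\sqrt{\max\{L,\ln(1/\delta)\}\ln(1/\delta)}\big)$. After a shift and a rescaling, (2) holds with degree $O(\sqrt{T\ell}+\ell)$. Chebyshev interpolation loses only a logarithmic factor in the error, so a suitable $p$ can be computed in $\tilde O(T)$ operations. Each multiplication by $p(\Theta(\zeta))$ then costs $\tilde O(\sqrt T)$ products.

The remaining work in a sketch of size $k$ is a QR factorization and a few multiplications of $n\times O(k)$ matrices. This takes $O(nk^2)$ operations classically. It takes $O(nk^{3/2})$ with the fast algorithms of [10], since the exponent of matrix multiplication is below $5/2$. Summing over all blocks gives $O(nT^2)$ and $O(nT^{3/2})$, respectively. Updating the vectors and anchors costs $O(mJ)$ per iteration. ∎

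The largest sketch needs $O(nT)$ memory, which is more than rank-one methods require. We have not tried to optimize constants or logarithms.

### 3.4. Examples and connections with earlier work

**Example 1 (Semidefinite feasibility).** Consider the constraints $\langle C_i,X\rangle\ge c_i$ on $X\in\mathcal S$, with $\|C_i-c_iI\|\le\omega$. Take $A_i=(C_i-c_iI)/\omega$. With probability $9/10$, in time $\tilde O(\mathrm{nnz}\,(\omega/\varepsilon)^{3/2})$, the method returns a pair for which either $\bar X$ violates no constraint by more than $\varepsilon$, or $\mathcal A\bar y\prec0$. The second case certifies infeasibility.

**Example 2 (Approximation in operator norm).** Consider the minimization of $\|C_0-\sum_iy_iC_i\|$ over $\|y\|_1\le1$, for rectangular matrices of norm at most 1. It is an instance of (1), with the symmetric dilations of $(C_0\pm C_i)/2$. It can thus be solved to accuracy $\varepsilon$ with $\tilde O(\varepsilon^{-3/2})$ products.

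**Dynamic trace estimation.** Sketching differences of slowly varying matrices appears in [11], and a binary tree of such differences in [23]. There, the matrix sequence is given in advance. Here it depends on the sketches, and the algorithm must itself keep it slow.

**Variance reduction.** Steps 2 and 3 extend the primal–dual iteration of [8]. A single anchor is used for variance reduction in [7], and [1] takes it to be a mean in the mirror space, as we do. Nested reference points appear in [25] for nonconvex finite sums.

The new step is to pair anchors at all dyadic scales with the $1/k$ error of Lemma 2. A bound on $\sum_t\|X_t-X_{t-1}\|_1^2$ alone controls the squared displacements over blocks of length $k$ only up to a factor $k$. The anchors remove this factor at all scales together, at the price of the factor $J+1$ in Lemma 3.

## 4. Optimality of the number of probes

We prove the lower bound in a model more generous than that of Definition 1. A *matrix query* returns the entire matrix $\mathcal A\xi$. One such query gives free access to its products, its exponential and its eigenvectors. Algorithm 1 can be run with $O(T)$ matrix queries, one per block, and $\tilde O(T)$ probes.

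**Theorem 3 (Lower bound).** *Let $c=10^{-7}$. For every sufficiently small $\varepsilon$, there are $m,n=O(\varepsilon^{-2})$ with the following property. For any randomized algorithm making at most $c\varepsilon^{-2}$ matrix queries and $c\varepsilon^{-1}$ probes, there is an instance of (1) on which it returns $y\in\Delta_m$ with $\lambda_{\max}(\mathcal Ay)\le\mathrm{OPT}+\varepsilon$ with probability less than $1/2$.*

The instance hides the traces of many Gaussian matrices. A good solution must be spread over matrices of negative trace, and each probe reveals only a small part of each trace. Conditioning a Gaussian instance on adaptive queries is a standard technique; see e.g. [5].

*Proof.* Let $r=\lfloor1/(12\varepsilon)\rfloor$ and $m=1152r^2$. Let $G_1,\dots,G_m$ be independent standard Gaussian vectors in the Euclidean space of symmetric $r\times r$ matrices. Write

$$
G_i=\theta_i\frac I{\sqrt r}+G_i^\circ,\qquad\operatorname{tr}G_i^\circ=0 .
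$$

The $\theta_i$ are independent standard normal variables, and they are independent of the $G_i^\circ$. Let $f_0,\dots,f_m$ be the canonical basis of $\mathbb R^{m+1}$, and define

$$
A_i=\frac12\Big(f_0f_i^\top+f_if_0^\top-\frac Ir\Big)\ \oplus\ \frac{G_i}{3\sqrt r}.
$$

Each $G_i$ is the symmetric part of a standard Gaussian matrix, so $\mathbb P[\|G_i\|>3\sqrt r]\le\exp(-r/2)$ by [9, Th. II.13]. Hence all $\|A_i\|\le1$ with probability $1-o(1)$ as $r\to\infty$. For $y\in\Delta_m$,

$$
\lambda_{\max}(\mathcal Ay)=\max\Big\{\frac12\Big(\|y\|_2-\frac1r\Big),\ \frac{\langle y,\theta\rangle}{3r}+\frac{\lambda_{\max}(\sum_iy_iG_i^\circ)}{3\sqrt r}\Big\}. \tag{8}
$$

*The optimal value.* With probability $1-o(1)$, at least $m/8$ indices have $\theta_i\le-1$. Let $y^\circ$ be uniform on these indices, so that $\|y^\circ\|_2\le1/(12r)$. Given $\theta$, the matrix $\sum_iy_i^\circ G_i^\circ$ has the law of $\|y^\circ\|_2\,G_1^\circ$. Its norm is thus at most $6\sqrt r\,\|y^\circ\|_2$ with probability $1-o(1)$. Then (8) gives $\mathrm{OPT}\le-1/(6r)$.

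On this event, every $\varepsilon$-optimal $y$ has value at most $-1/(12r)$. A traceless matrix has a nonnegative largest eigenvalue, so (8) implies

$$
\|y\|_2\le\frac1r\qquad\text{and}\qquad\langle y,\theta\rangle\le-\frac14. \tag{9}
$$

*What the algorithm learns.* Fix its random seed. We strengthen a probe $(v,v')$ by revealing $G_i\tilde v$ for all $i$, where $\tilde v$ consists of the last $r$ coordinates of $v$. Let $\mathcal Y\subseteq\mathbb R^m$ be the span of the matrix queries, and $\mathcal V\subseteq\mathbb R^r$ the span of the vectors $\tilde v$. Since $1/\varepsilon\le24r$, we have $\dim\mathcal Y\le576cr^2$ and $\dim\mathcal V\le24cr$.

Each answer is a linear function of $(G_i)_i$, chosen from the earlier answers. By induction on the queries, the conditional law of $(G_i)_i$ given the transcript is its conditional mean plus a standard Gaussian vector in

$$
\mathcal Y^\perp\otimes\{G\text{ symmetric}:G\mathcal V=0\}.
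$$

Consequently $\theta=\hat\theta+\theta'$, where $\hat\theta$ is determined by the transcript. Conditionally on the transcript, $\theta'$ is a centered Gaussian vector with covariance $(1-\dim\mathcal V/r)P_{\mathcal Y^\perp}$. Therefore

$$
\mathbb E\|\hat\theta\|_2^2=m-\mathbb E\|\theta'\|_2^2\le576cr^2+24cm=28224\,cr^2 .
$$

*Conclusion.* If the output satisfies (9), one of two events occurs.

- The first is $\|\hat\theta\|_2\ge r/8$. By Markov's inequality, its probability is at most $64\cdot28224\,c<1/5$.
- The second is that $\|y\|_2\le1/r$ and $\langle y,\theta'\rangle\le-1/8$. Since $y$ is determined by the transcript, Chebyshev's inequality bounds its probability by $64/r^2$.

The success probability is thus at most $1/5+o(1)$. This remains true after averaging over the seed and conditioning on $\max_i\|A_i\|\le1$. Some valid instance therefore has success probability below $1/2$. ∎

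Theorems 2 and 3 show that the total number of matrix queries and probes needed for (1) is $1/\varepsilon$, up to logarithmic factors. Since a matrix query simulates a product, every method also needs $\Omega(1/\varepsilon)$ products and probes in total. For diagonal $A_i$, problem (1) is a matrix game, which can be solved with $\tilde O(\varepsilon^{-2/3})$ such operations [18]. Theorem 3 shows that this speed-up does not extend to semidefinite programs.

## Appendix A. Two standard inequalities

**Lemma 5 (Pinsker's inequality without normalization).** *Let $X\succeq0$ and $W\succ0$ have traces $x>0$ and $w$. Then*

$$
\|X-W\|_1^2\le4\max\{x,w\}\,D(X,W).
$$

*If $x=1$, then also $D(X,W)\ge w/2-1$.*

*Proof.* We have

$$
D(X,W)=x\,D(X/x,W/w)+\big(x\ln(x/w)-x+w\big).
$$

The quantum Pinsker inequality states that $D(U,U')\ge\frac12\|U-U'\|_1^2$ for $U,U'\in\mathcal S$. By Taylor's formula, the scalar term is at least $(x-w)^2/(2\max\{x,w\})$. The first claim follows by squaring

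$$
\|X-W\|_1\le x\,\|X/x-W/w\|_1+|x-w| .
$$

For $x=1$, the scalar term equals $w-1-\ln w\ge w/2-1$. ∎

**Lemma 6 (Nemirovski's inequality).** *For square-integrable martingale differences $d_k\in\mathbb R^N$ with $N\ge4$,*

$$
\mathbb E\Big\|\sum_kd_k\Big\|_\infty^2\le5.5\,\ln N\sum_k\mathbb E\|d_k\|_\infty^2 .
$$

*Proof.* Let $q=2\ln N$. The function $\psi=\|\cdot\|_q^2$ satisfies $\psi(z+d)\le\psi(z)+\langle\nabla\psi(z),d\rangle+(q-1)\psi(d)$. Apply this along the partial sums and take expectations. Then use $\|z\|_\infty^2\le\psi(z)\le\exp(1)\|z\|_\infty^2$. ∎
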